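\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathsf m}

\begin{document}

\title[Sharp pseudolocality on incomplete manifolds]{Sharp pseudolocality for arbitrary Ricci flows on incomplete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that pseudolocality holds for every smooth Ricci flow, complete or not, as long as a ball around the base point stays relatively compact. If the initial local entropy at each scale $t$ is at least $-\delta$ on the ball of radius $L\sqrt t$, where $\delta\le 10^{-6}$ and $L$ is large, then $t|\Rm|\le 32\sqrt\delta+Ce^{-L^2/C}$ with $C=C(n)$. The square root and the Gaussian decay are both optimal. A bound $|\Rm|\le a/t$ holds for every $\delta$ below the entropy gap $\delta_n$ of ancient solutions, and fails above it. We show that $\delta_n\ge 2^{-12}$ in all dimensions and compute $\delta_2$ and $\delta_3$. As applications we obtain existence theorems for Ricci flow under the same threshold, and dimension-free gap theorems for Ricci-flat manifolds and shrinking solitons.
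\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow \cite{H1} is a family of Riemannian metrics with $\partial_tg=-2\Rc$. Perelman's pseudolocality theorem \cite{P} says that an almost Euclidean region cannot acquire large curvature quickly, whatever happens elsewhere. He proved it on closed manifolds. Chau, Tam and Yu \cite{CTY} treated complete flows of bounded curvature, and Tian and Wang \cite{TW} gave a version under a Ricci lower bound. Wang \cite{W1,W2} unified these results by means of the local entropies
\[
\bmu(\Omega,g,\tau)=\inf_\varphi\mathcal W(g,\varphi,\tau),\qquad
\bnu(\Omega,g,\tau)=\inf_{0<s\le\tau}\bmu(\Omega,g,s).
\]
Here $\varphi$ runs over the Lipschitz functions with compact support in $\Omega$ and $\int\varphi^2=1$, and
\[
\mathcal W(g,\varphi,\tau)=\int\big(\tau(4|\nabla\varphi|^2+R\varphi^2)-\varphi^2\log\varphi^2\big)\,dg-n-\frac n2\log(4\pi\tau).
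\]
He showed that for each $\alpha>0$ there is $\delta(\alpha,n)>0$ such that a complete flow of bounded curvature with
\begin{equation}\label{wang}
\bmu\big(B_{g_0}(x_0,\delta^{-1}\sqrt t),g_0,t\big)\ge-\delta^2\qquad(0<t\le T)
\end{equation}
satisfies $|\Rm|\le\alpha/t$ on $B_{g(t)}(x_0,\alpha^{-1}\sqrt t)$. Chan, Ma and Zhang \cite{CMZ} gave a second proof. Recently Huang and Peng \cite{HP1,HP2} removed the curvature bound. Their theorem still requires every time slice to be complete.

Some hypothesis must replace completeness, as an example of Topping shows \cite[Example 21.5]{RF3}. A thin capped cylinder becomes extinct very quickly under the flow. Pulling this flow back by an immersion of a flat square gives an incomplete flow whose initial metric is flat and whose curvature blows up as early as we please. Cheng proved that one can nevertheless always construct a good solution.

\begin{thm}[Cheng \cite{Cheng}]\label{cheng}
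Given $\alpha>0$ and $n\ge2$, there are $\delta,\epsilon>0$ with the following property. If $B=B_{g_0}(x_0,\delta^{-1}\sqrt T)\Subset M^n$ and $\bnu(B,g_0,T)\ge-\delta^2$, then for each $\eta\in(0,1)$ some Ricci flow starting from $g_0$ exists on $B_{g_0}(x_0,(1-\eta)\delta^{-1}\sqrt T)\times[0,(\epsilon\eta)^2T]$, has $|\Rm|\le\alpha/t$, and has volume ratios at least $(1-\alpha)\omega_n$ at all radii below $\alpha^{-1}\sqrt t$.
\end{thm}

These results leave three questions. Which incomplete flows satisfy pseudolocality? How does the curvature bound depend on the entropy? How negative may the entropy be?

To state our answers, let $\Ent=\inf_{t\le0,\,\tau>0}\bmu(M,g(t),\tau)$ denote the entropy of an ancient flow, and put
\[
\delta_n=\inf\big\{-\Ent:\ (M^n,g(t))_{t\le0}\text{ is a complete nonflat Ricci flow of bounded curvature}\big\}.
\]
We write $B_t$ and $d_t$ for the balls and the distance of $g(t)$. Throughout, $|\Rm|^2=R_{ijkl}R^{ijkl}$.

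\begin{thm}\label{main}
Let $n\ge2$ and $0\le\delta<\delta_n$. There are constants $a$ and $L_0$, depending only on $n$ and $\delta$, with the following properties. Let $(M^n,g(t))$, $t\in[0,T]$, be any smooth Ricci flow, not necessarily complete. Suppose that for some $x_0\in M$ and $L\ge L_0$,
\begin{align}
B_t(x_0,L\sqrt T)&\Subset M&&\text{for all }t\in[0,T],\label{cpt}\\
\bmu\big(B_0(x_0,L\sqrt t),g(0),t\big)&\ge-\delta&&\text{for all }t\in(0,T].\label{ent}
\end{align}
Then the following hold for $t\in(0,T]$ and $x\in B_t(x_0,L\sqrt t/100)$.
\begin{enumerate}[\rm(i)]
\item $t|\Rm|(x,t)\le a$.
\item If $\delta\le10^{-6}$, then we may take $a=1/16$ and $L_0=L_0(n)$, and
\begin{equation}\label{sharp}
t|\Rm|(x,t)\le32\sqrt\delta+Ce^{-L^2/C},\qquad C=C(n).
\end{equation}
\item Given $\alpha>0$, if $\delta$ and $L^{-1}$ are smaller than a constant depending on $\alpha$ and $n$, then $\operatorname{inj}_{g(t)}(x)\ge\alpha^{-1}\sqrt t$ and $\Vol_{g(t)}B_t(x,\rho)\ge(1-\alpha)\omega_n\rho^n$ for $\rho<\alpha^{-1}\sqrt t$.
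\end{enumerate}
\end{thm}

Condition \eqref{cpt} is automatic for complete flows, so the theorem contains those of Wang and of Huang and Peng. Under \eqref{wang} it gives $t|\Rm|\le33\delta$ once $\delta\le\delta(n)$. Topping's example shows that \eqref{cpt} cannot be dropped. In Section \ref{applications} we show that the power $\sqrt\delta$ and the Gaussian decay in \eqref{sharp} are optimal, and that (i) is false for every $\delta>\delta_n$.

The threshold is bounded below independently of the dimension. Let $\Theta_n=\big(\frac{n-1}{2\pi e}\big)^{n/2}\Vol(S^n)$ be the Gaussian density of the round sphere \cite{CHI}.

\begin{thm}\label{gap}
For all $n\ge2$ we have $2^{-12}\le\delta_n\le-\log\Theta_n$. The upper bound is attained for $n=2,3$, so that
\[
\delta_2=1-\log2,\qquad \delta_3=\tfrac32-\log(2\sqrt\pi).
\]
\end{thm}

It is natural to expect $\delta_n=-\log\Theta_n$ in all dimensions. We have not been able to prove this for $n\ge4$. We also make no claim that the constants $32$, $10^{-6}$ and $2^{-12}$ are optimal.

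Next we sharpen Theorem \ref{cheng}. For an open set $U$, write $U_s=\{x\in U:B_{g_0}(x,s)\Subset U\}$.

\begin{thm}\label{exist}
Let $0\le\delta<\delta_n$. There is $\epsilon=\epsilon(n,\delta)>0$, depending only on $n$ if $\delta\le10^{-6}$, with the following property. Let $(M^n,g_0)$ be a Riemannian manifold, not necessarily complete, and let $U\Subset M$ be open. Suppose that $\bnu(B_{g_0}(x,r),g_0,T)\ge-\delta$ for all $x\in U_r$. Then there is a smooth Ricci flow on $U_{2r}\times[0,\min\{T,\epsilon r^2\}]$ with $g(0)=g_0$, and it satisfies {\rm(i)--(iii)} at every point $(x,t)$, $t>0$, with $L=r/(4\sqrt t)$.
\end{thm}

In the setting of Theorem \ref{cheng}, take $U=B$ and $2r=\eta\delta^{-1}\sqrt T$. For $\delta\le10^{-3}$ the flow then satisfies $t|\Rm|\le32\delta+Ce^{-\eta^2T/(C\delta^2t)}$. It exists on the whole interval $[0,T]$ as soon as $\eta\ge C\delta$.

Under Perelman's original hypotheses we obtain the following.

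\begin{cor}\label{perelman}
Let $(M^n,g(t))$, $t\in[0,T]$, be a smooth Ricci flow with $B_t(x_0,r)\Subset M$ for all $t$. Suppose that at time zero $R\ge-r^{-2}$ on $B_0(x_0,r)$, and that $\operatorname{Area}(\partial\Omega)^n\ge(1-\delta)n^n\omega_n\Vol(\Omega)^{n-1}$ for all regular domains $\Omega$ in this ball, where $\delta\le10^{-7}$. Then for $0<t\le\min\{T,\epsilon(n)r^2\}$,
\[
|\Rm|\le\frac{46\sqrt\delta}{t}+\frac{C(n)}{r\sqrt t}\qquad\text{on }B_t(x_0,r/100).
\]
\end{cor}

We give two further applications. The first extends the existence theorem of \cite{Cheng} for complete metrics of unbounded curvature from small $\delta$ to all $\delta<\delta_n$.

\begin{cor}\label{complete}
Let $(M^n,g_0)$ be complete, and suppose that $\bnu(B_{g_0}(x,r),g_0,T)\ge-\delta>-\delta_n$ for all $x\in M$. Then there is a complete Ricci flow on $M\times[0,\min\{T,\epsilon r^2\}]$ with $g(0)=g_0$ which satisfies the estimates of Theorem \ref{exist}.
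\end{cor}

The second gives the gap theorems of Anderson \cite{A} and Yokota \cite{Y} with an explicit constant independent of the dimension.

\begin{cor}\label{rigid}
In every dimension, a complete Ricci-flat manifold with asymptotic volume ratio greater than $\exp(-2^{-12})$ is Euclidean. A complete gradient shrinking soliton with entropy greater than $-2^{-12}$ is the Gaussian soliton.
\end{cor}

Section \ref{prelim} collects known results. Section \ref{tools} proves our two main tools, a purely local entropy monotonicity theorem and a dimension-free $\varepsilon$-regularity theorem. Theorems \ref{main}, \ref{gap} and \ref{exist} are proved in Section \ref{proofs}. Section \ref{applications} contains the corollaries and the examples.

\section{Preliminaries}\label{prelim}

We put $\Box=\partial_t-\Delta$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$. We use freely Shi's existence theorem and derivative estimates \cite{Sh}, their version with initial derivative bounds \cite[Theorem 14.16]{RF2}, and Hamilton's compactness theorem. We also use the inequality
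\begin{equation}\label{Rm}
\Box|\Rm|^2\le16|\Rm|^3,
\end{equation}
whose constant does not depend on $n$; see \cite{CLN}.

For a smooth function $u=(4\pi\tau)^{-n/2}e^{-f}$, Perelman's Harnack quantity is
\[
Q=\tau(2\Delta f-|\nabla f|^2+R)+f-n.
\]
If $\eta$ is Lipschitz with compact support and $I=\int\eta^2u>0$, integration by parts gives
\begin{equation}\label{cut}
\mathcal W\big(g,\eta\sqrt{u/I},\tau\big)=\log I+\frac1I\int\big(\eta^2Q+4\tau|\nabla\eta|^2-\eta^2\log\eta^2\big)u.
\end{equation}

\begin{lem}[{\cite[Lemma 8.3]{P}, \cite[\S17]{H2}, \cite[\S3]{ST1}}]\label{dist}
There is $\gamma=\gamma(n)$ such that the following hold on any Ricci flow. In {\rm(a)} and {\rm(b)}, assume that $x\in B_t(x_0,r)\Subset M$ and write $d=d_t(x_0,x)$.
\begin{enumerate}[\rm(a)]
\item If $\Rc\le(n-1)K$ on $B_t(x_0,\rho)$ and $d\ge\rho$, then $\Box d\ge-(n-1)(\frac23K\rho+\rho^{-1})$ in the barrier sense, and hence in the sense of distributions.
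\item If $\Rc\le(n-1)K$ on $B_t(x_0,r)$, then $\partial_td\ge-\gamma\sqrt K$.
\item If $B_0(x_0,r)\Subset M$ and $|\Rm|\le a/t$ on this set, then $B_t(x_0,r-\gamma\sqrt{at})\subset B_0(x_0,r)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{psi}
Suppose that $B_t(x_0,r)\Subset M$ for all $t\in[0,T]$, where $r>\sqrt T$, and that $|\Rm|\le a/t$ on $B_t(x_0,\sqrt t)$. Then
\[
\psi=\big(d_t(x_0,\cdot)^2+t\big)^{1/2}+2n(a+1)\sqrt t
\]
satisfies $|\nabla\psi|\le1$ and $\Box\psi\ge0$ on $\{d_t(x_0,\cdot)<r,\ t>0\}$.
\end{lem}

\begin{proof}
Let $p=(d^2+t)^{1/2}$, which is smooth near $x_0$. Apply Lemma \ref{dist}(a) with $\rho=\min\{d,\sqrt t\}$. Since $d/(p\rho)\le t^{-1/2}$,
\[
\Box p=\frac dp\,\Box d+\frac1{2p}-\frac t{p^3}\ge-\frac{(n-1)(a+1)+1}{\sqrt t}\ge-\frac{n(a+1)}{\sqrt t}.\qedhere
\]
\end{proof}

If $B_t(x_0,r)\Subset M$ for all $t\in[0,T]$ and $r'<r$, then $\bigcup_tB_t(x_0,r')\Subset M$. Indeed, $B_t(x_0,r')\subset B_{t_0}(x_0,r)$ for $t$ near $t_0$.

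\begin{thm}[Wang \cite{W1,W2}]\label{facts}\
\begin{enumerate}[\rm(a)]
\item If $B=B(x,\rho)\Subset M$, $\bnu(B,g,\rho^2)\ge-Y$ and $R\le Y\rho^{-2}$ on $B$, then $\Vol B\ge c(n,Y)\rho^n$.
\item If $R\ge-\Lambda$ on $\Omega\Subset M$ with $\Lambda\ge0$, and $\operatorname{Area}(\partial D)^n\ge\theta n^n\omega_n\Vol(D)^{n-1}$ for all regular domains $D\Subset\Omega$, then $\bmu(\Omega,g,\tau)\ge\log\theta-\Lambda\tau$.
\item A complete manifold of bounded curvature with $\bnu(M,g,\tau)\ge0$ for some $\tau>0$ is Euclidean.
\end{enumerate}
\end{thm}

The next statement combines Hochard's conformal completion \cite[Corollaire IV.1.2]{Ho} with Shi's theorem.

\begin{thm}\label{hochard}
There are $\beta(n),\Lambda(n)>0$ such that if $(V^n,h_0)$ has $|\Rm|\le\rho^{-2}$, then there is a Ricci flow on $\{x:B_{h_0}(x,\rho)\Subset V\}\times[0,\beta\rho^2]$ which starts from $h_0$ and has $|\Rm|\le\Lambda\rho^{-2}$.
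\end{thm}

On a complete flow of bounded curvature, let $K(x,t;y,s)$ be the heat kernel and put $d\m_{x,t;s}=K(x,t;\cdot,s)\,dg(s)$. The pointed Nash entropy \cite{HN,B} is
\[
\N_{x,t}(\tau)=-\int\log K(x,t;\cdot,t-\tau)\,d\m_{x,t;t-\tau}-\frac n2\log(4\pi\tau)-\frac n2.
\]

\begin{thm}[{\cite[Theorems 1.10 and 1.14]{CMZ}}]\label{nash}
On a complete flow of bounded curvature the following hold.
\begin{enumerate}[\rm(a)]
\item $\bmu(M,g(t-\tau),\tau)\le\N_{x,t}(\tau)\le0$.
\item If $|\Rm|\le1$ on $M\times[0,1]$ and $L\ge C$, then $\N_{x,1}(1)\ge\bmu(B_0(x,L),g(0),1)-Ce^{-L^2/C}$.
\item If the flow is ancient and $\lim_{\tau\to\infty}\N_{x,0}(\tau)$ is finite, then this limit equals $\Ent$.
\end{enumerate}
\end{thm}

In \cite{CMZ}, the ball in (b) is centered at a point $z$ with $\int d_0(z,\cdot)^2\,d\m_{x,1;0}\le H_n$, where $H_n$ is a dimensional constant. Such a point satisfies $d_0(x,z)\le C$, because Lemma \ref{psi} gives $\int d_0(x,\cdot)\,d\m_{x,1;0}\le\psi(x,1)\le C$.

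\section{The local monotonicity and $\varepsilon$-regularity theorems}\label{tools}

\subsection{Local monotonicity}
Wang \cite{W1} and Zhang \cite{Z} evolve a local minimizer by the conjugate heat equation, prove a pointwise upper bound for $Q$, and then cut off. The pointwise bound is a global fact, and this is where completeness enters \cite{W1,HP2}. We instead add a killing term to the equation, which prevents the solution from seeing the edge of the domain. The pointwise bound is lost, but an $L^2$ version of it survives.

\begin{thm}\label{mono}
There is an absolute constant $\ell_0$ with the following property. Let $(M,g(t))$, $t\in[0,T]$, be a smooth Ricci flow and let $\ell\ge\ell_0\sqrt T$. Let $z\le\ell$ be a continuous function on $M\times[0,T]$ which equals $\ell$ outside $\mathcal K\times[0,T]$ for some compact set $\mathcal K$. Suppose that for $t>0$ it is locally Lipschitz, with $|\nabla z|\le1$ and $\Box z\ge0$ in the sense of distributions. Then for $0<\tau_0\le T$,
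\[
\bmu\big(\{z(\cdot,T)<0\},g(T),\tau_0\big)\ge\bmu\big(\{z(\cdot,0)<\ell\},g(0),\tau_0+T\big)-e^{-\ell^2/(20T)}.
\]
\end{thm}

\begin{proof}
Scale so that $T=1$, and call the left side $\mu_1$. We may assume that $\{z(\cdot,1)<0\}$ is nonempty. In this proof $C$ and $C_1$ denote absolute constants.

Double a smooth compact connected domain containing $\mathcal K$ in its interior. This gives a closed manifold $N$ with a smooth family of metrics, still called $g(t)$, which agrees with the given one on an open set $U\supset\mathcal K$. Extend $z$ by $\ell$. Put $s=1-t$ and $\tau=\tau_0+s\le2$, and write $\partial_sg=2h$. Thus $h=\Rc$ on $U$. Constants denoted by $C_*$ may depend on $(N,g(t))$, $\tau_0$ and $\mu_1$, but on nothing chosen below.

\smallskip
\emph{Step 1: the killing rate.} Let $\zeta:\mathbb R\to[0,1]$ be smooth and nonincreasing, with $\zeta=1$ on $(-\infty,\ell-2]$, $\zeta=0$ on $[\ell-1,\infty)$ and $|\zeta'|+|\zeta''|\le C$. For $\varepsilon\in(0,1)$ and $b=(\ell-3)/4$, define functions of one variable by
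\[
\sigma=\frac1{\zeta+\varepsilon}\ge\frac12,\qquad\Phi(z)=e^{bz}\sigma(z)^4.
\]
Then $\Phi'\ge0$, and
\[
\Phi''/\Phi=(b-4\zeta'\sigma)^2-4\zeta''\sigma+4\zeta'^2\sigma^2\le2b^2+C_1\sigma^2.
\]
Put $A=C_1+2$ and $\kappa=A(\sigma^2-(1+\varepsilon)^{-2})\ge0$. This function vanishes on $(-\infty,\ell-2]$ and satisfies $\kappa'^2+\kappa\le C\sigma^6$. Hence $\kappa'^2+\kappa\le Ce^{-b(\ell-2)}\sigma^2\Phi$. On $[\ell-1,\infty)$ it equals a constant $\kappa_\varepsilon$, and $\kappa_\varepsilon\to\infty$ as $\varepsilon\to0$.

Let $k=\kappa(\tilde z)$, where $\tilde z$ is a smooth approximation of $z$ with $|\nabla\tilde z|\le2$. From now on $\sigma$ and $\Phi$ are evaluated at $z$. If $\sup|\tilde z-z|$ is small enough, then $k=\kappa_\varepsilon$ outside $U$, and
\begin{equation}\label{k}
k\ge(C_1+1)\sigma^2-A,\qquad8|\nabla k|^2+2k\le Ce^{-b(\ell-2)}\sigma^2\Phi+\varepsilon.
\end{equation}

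\emph{Step 2: the data at $s=0$.} Let $V\ge0$ be smooth on $N$, with $V=0$ on $\{z(\cdot,1)\le0\}$ and $V\ge j$ on $\{z(\cdot,1)\ge1\}$. The functional $\mathcal W(g(1),\varphi,\tau_0)+\int V\varphi^2$ has a smooth positive minimizer $\varphi$ on $N$ \cite{Ro}, and its minimum is at most $\mu_1$. For $u_0=\varphi^2$, the Euler--Lagrange equation says that $Q+V$ equals this minimum. Therefore $Q\le\mu_1$. Also $\int Vu_0\le\mu_1-\bmu(N,g(1),\tau_0)$, so the mass of $u_0$ on $\{z\ge1\}$ tends to zero as $j\to\infty$. Fix $j$ so large that $\int\Phi u_0\le2e^b$.

Let $u=(4\pi\tau)^{-n/2}e^{-f}$ be the solution on $N$ of
\[
\partial_su=\Delta u-(\tr h)u-ku,\qquad u|_{s=0}=u_0.
\]
It is smooth and positive. Moreover $\frac d{ds}\int u=-\int ku$, so $\int u\le1$.

\smallskip
\emph{Step 3: little mass is killed.} We have $\Box\Phi=\Phi'\Box z-\Phi''|\nabla z|^2\ge-(2b^2+C_1\sigma^2)\Phi$. By \eqref{k},
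\[
\frac d{ds}\int\Phi u=-\int(\Box\Phi+k\Phi)u\le(2b^2+A)\int\Phi u-\int\sigma^2\Phi u.
\]
Gronwall's inequality gives $\int\Phi u|_{s=1}+\int_0^1\!\int\sigma^2\Phi u\le2e^{2b^2+A+b}$. Since $2b^2+b-b(\ell-2)=-(\ell-3)^2/8$, it follows that
\begin{equation}\label{mass}
\int_0^1\!\!\int(8|\nabla k|^2+2k)u+\int_{\{z\ge\ell-2\}}u\,\Big|_{s=1}\le E+\varepsilon,\qquad E:=Ce^{-(\ell-3)^2/8}.
\end{equation}

\emph{Step 4: the Harnack quantity.} Put
\[
\mathcal L=\partial_s-\Delta+2\nabla f\cdot\nabla,\qquad S=\Rc+\nabla^2f-\frac g{2\tau}.
\]
For a function $F$ we have $\frac d{ds}\int Fu=\int(\mathcal LF-kF)u$. When $k=0$ and $h=\Rc$, Perelman's formula \cite[Proposition 9.1]{P} reads $\mathcal LQ=-2\tau|S|^2$. In our case $\partial_sf$ has the extra terms $k$ and $\tr h-R$, and $\partial_sg$ has the extra term $2(h-\Rc)$. Hence
\[
\mathcal LQ=-2\tau|S|^2+2\tau(\Delta k-\nabla f\cdot\nabla k)+k+\mathcal E,
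\]
where $\mathcal E=0$ on $U$ and $|\mathcal E|\le C_*(1+|\nabla f|^2+|\nabla^2f|)$ elsewhere.

Let $q=(Q-\mu_1)_+$. Then $q^2$ is $C^{1,1}$ and $\mathcal Lq^2=2q\mathcal LQ-2|\nabla q|^2$ almost everywhere. Integrating the term with $\Delta k$ by parts, we get
\[
\frac d{ds}\int q^2u=\int\Big(-2|\nabla q|^2-4\tau\nabla q\cdot\nabla k+2qk-kq^2+2q(\mathcal E-2\tau|S|^2)\Big)u.
\]
The first two terms sum to at most $8|\nabla k|^2$, and $2qk-\frac12kq^2\le2k$. What remains is
\[
\mathcal R=2q(\mathcal E-2\tau|S|^2)-\tfrac12kq^2,
\]
which is nonpositive on $U$.

Consider a point outside $U$ at which $q>0$. The inequality $Q>\mu_1$ gives $|\nabla f|^2\le C_*(1+|\nabla^2f|+f_+)$. Since $|\nabla^2f|\le|S|+C_*$, we obtain $\mathcal E-2\tau|S|^2\le C_*(1+f_+)$. Thus $\mathcal R\le C_*(1+f_+)^2/\kappa_\varepsilon$. Finally $(1+f_+)^2u\le C_*(1+u)$, so $\int\mathcal Ru\le C_*/\kappa_\varepsilon$. As $q=0$ at $s=0$, \eqref{mass} yields
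\begin{equation}\label{q}
\int q^2u\,\Big|_{s=1}\le E+\varepsilon+C_*/\kappa_\varepsilon.
\end{equation}

\emph{Step 5: cutting off.} Choose $\varepsilon$ with $\varepsilon+C_*/\kappa_\varepsilon\le E$. At $s=1$ let $\eta=\zeta(z(\cdot,0))$, which has compact support in $\{z(\cdot,0)<\ell\}$. By \eqref{mass}, $1\ge I:=\int\eta^2u\ge1-2E\ge\frac12$ if $\ell_0$ is large. The function $4\tau|\nabla\eta|^2-\eta^2\log\eta^2$ is bounded by $C$ and vanishes on $\{z<\ell-2\}$. Since $Q\le\mu_1+q$, formulas \eqref{cut}, \eqref{mass} and \eqref{q} give
\[
\mathcal W\big(g(0),\eta\sqrt{u/I},\tau_0+1\big)\le\mu_1+C(\sqrt E+E)\le\mu_1+e^{-\ell^2/20}
\]
for $\ell_0$ large.
\end{proof}

\begin{cor}\label{balls}
Under the hypotheses of Lemma \ref{psi}, if $r\ge C(n,a)\sqrt T$ and $0<\tau\le T$, then
\[
\bmu\big(B_T(x_0,r/4),g(T),\tau\big)\ge\bmu\big(B_0(x_0,r),g(0),\tau+T\big)-e^{-r^2/(320T)}.
\]
\end{cor}

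\begin{proof}
Apply Theorem \ref{mono} with $\ell=r/4$ and $z=\min\{\psi-r/2,\ r/4\}$, which is a minimum of supersolutions. We have $z=\ell$ outside $B_t(x_0,3r/4)$, and $z(\cdot,T)<0$ on $B_T(x_0,r/4)$.
\end{proof}

\subsection{Dimension-free $\varepsilon$-regularity}
The $\varepsilon$-regularity theorems of Hein and Naber \cite{HN} and Bamler \cite{B} rest on compactness arguments. We give a direct estimate, using the Fisher metric $G$ of the heat kernel. The bound $G\le g$ is due to Bamler \cite{B}. The tensor $G$, its relation to the Nash entropy, and the splitting maps that it produces are studied by Chow and Koirala \cite{CK}. We apply the Ricci identity to such maps to bound the full curvature tensor.

\begin{thm}\label{eps}
Let $(M,g(t))$, $t\in[0,1]$, be a complete Ricci flow of any dimension with $|\Rm|\le\frac14$. Then $|\Rm|(x,1)\le16\sqrt{-\N_{x,1}(1)}$ for all $x\in M$.
\end{thm}

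\begin{proof}
With $K=K(x,t;y,0)$, define
\[
G(x,t)=2t\int\frac{\nabla_xK\otimes\nabla_xK}K\,dg_0(y),\qquad D=n-\tr G.
\]
We first claim that
\begin{equation}\label{fisher}
t^2|\Rm|^2(x,t)\le23\,D(x,t).
\end{equation}
By scaling it suffices to treat $t=1$. Write $\m_s=\m_{x,1;s}$.

Let $\phi\in C_c^\infty(M;\mathbb R^n)$, and let $w=(w_1,\dots,w_n)$ be the bounded solution of $\Box w=0$ with $w(\cdot,0)=\phi$. The function $w$ and its gradient are bounded, and all its derivatives are bounded away from $t=0$. So $\frac d{ds}\int F\,d\m_s=\int\Box F\,d\m_s$ for each function $F$ used below. The Hessian of $w$ solves the Lichnerowicz heat equation \cite{CLN}, and $|R_{kijl}v_{kl}v_{ij}|\le|\Rm||v|^2$. Therefore
\[
\Box|w|^2=-2|\nabla w|^2,\quad\Box|\nabla w|^2=-2|\nabla^2w|^2,\quad\Box|\nabla^2w|^2\le-2|\nabla^3w|^2+|\nabla^2w|^2.
\]
Put $e_i(s)=\int|\nabla^iw|^2\,d\m_s$. The first two identities give
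\begin{equation}\label{X}
X:=\frac12\int|\phi|^2\,d\m_0-|\nabla w|^2(x,1)=\frac12|w(x,1)|^2+2\int_0^1se_2\,ds.
\end{equation}
In particular $X\ge0$. Since $\nabla w(x,1)=\int\phi\,\nabla_x\log K\,d\m_0$, duality shows that $\nabla_x\log K\in L^2(\m_0)$ and $0\le G\le g$.

The third inequality gives $(s^2e_2)'\le3se_2-2s^2e_3$. By \eqref{X}, $s^2e_2\to0$ along some sequence $s\to0$. Hence $\int_0^1s^2e_3\le\frac34X$.

Let $J:\mathbb R^n\to TM$ send the $a$-th basis vector to $\nabla w_a$, and let $\Rm\cdot J$ have components $R_{ijkl}\nabla_lw_a$. The Ricci identity gives $|\Rm\cdot J|\le2|\nabla^3w|$. With the norm $\|F\|^2=\int_0^1s^2\int|F|^2\,d\m_s\,ds$, we conclude that
\begin{equation}\label{RJ}
\|\Rm\cdot J\|^2\le3X.
\end{equation}

Next let $P$ be the distance, in the Hilbert--Schmidt norm, from $J$ to the set of linear isometries $\mathbb R^n\to TM$. Then
\[
P^2=|J|^2-2\tr(J^*J)^{1/2}+n.
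\]
In Uhlenbeck's moving frame, $J$ solves the heat equation. The function $\tr(J^*J+\varepsilon)^{1/2}$ is smooth, convex in $J$, and independent of the orthonormal frame, so it is a subsolution. Letting $\varepsilon\to0$, we get
\[
\int P^2\,d\m_s\le Y+2\int_s^1e_2,\qquad Y:=P^2(x,1).
\]
By \eqref{X}, this implies $\|P\|^2\le\frac13Y+\frac23\int_0^1s^3e_2\le\frac13(X+Y)$.

If $O$ is a nearest isometry to $J$, then $|\Rm|=|\Rm\cdot O|\le|\Rm\cdot J|+\frac14P$. With \eqref{RJ} this gives
\[
\|\Rm\|^2\le\Big(\sqrt3+\frac1{4\sqrt3}\Big)^2(X+Y)=\frac{169}{48}(X+Y).
\]
Now fix an orthonormal basis of $T_xM$ and let $\phi$ tend to $2\nabla_x\log K$ in $L^2(\m_0)$. Then $J(x,1)\to G$, $X\to\tr G-\tr G^2$ and $Y\to\tr(1-G)^2$. Thus $X+Y\to D$.

On the other hand, \eqref{Rm} gives $\Box|\Rm|^2\le4|\Rm|^2$, so
\begin{equation}\label{back}
\int|\Rm|^2\,d\m_s\ge e^{-4(1-s)}|\Rm|^2(x,1).
\end{equation}
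As $\int_0^1s^2e^{-4(1-s)}ds=(5-e^{-4})/32>0.155$ and $169/48<23\cdot0.155$, this proves \eqref{fisher}.

Finally let $\N(x,t)=\N_{x,t}(t)$. Since $\Box_x(-K\log K)=|\nabla_xK|^2/K$, we have $\Box(-\N)=D/(2t)\ge0$. This is the computation in \cite[Theorem 5.9]{B}; see \cite[\S4]{MZ} for complete flows of bounded curvature. Since $-\N\ge0$, the maximum principle on an exhaustion of $M$ gives the first inequality in
\[
-\N(x,1)\ge\int_0^1\!\!\int\frac D{2t}\,d\m_t\,dt\ge\frac{|\Rm|^2(x,1)}{46}\int_0^1te^{-4(1-t)}dt\ge\frac{|\Rm|^2(x,1)}{256}.
\]
The second follows from \eqref{fisher} and \eqref{back}. The third holds because the last integral exceeds $3/16$.
\end{proof}

We also need a local version.

\begin{lem}\label{local}
Let $g(t)$, $t\in[-\frac12,1]$, be a Ricci flow with $B=B_0(x,L)\Subset M$. Suppose that $|\Rm|\le\frac18$ on $B\times[-\frac12,1]$, that $|\Rm|\le\frac1{16}$ on $B\times\{0\}$, and that $\bnu(B,g(0),1)\ge-\delta$ with $0\le\delta\le1$. Then
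\[
|\Rm|(x,1)\le16\sqrt\delta+Ce^{-L^2/C}.
\]
\end{lem}

\begin{proof}
We may assume that $L$ is large. On $B_0(x,L-2)\times[0,1]$, all derivatives of curvature are bounded. By Theorem \ref{facts}(a), the injectivity radius of $g(0)$ is bounded below there. Let $d=d_0(x,\cdot)$. A partition of unity gives a smooth function $\tilde d$ on this ball with $|\tilde d-d|\le1$ and $|\nabla\tilde d|+|\nabla^2\tilde d|\le C$.

Let $\xi=\chi(\tilde d/L)$, where $\chi:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,\frac12]$, and vanishes on $[\frac34,\infty)$. The metric $\xi^{-2}g(0)$ is complete on the component of $\{\xi>0\}$ containing $x$. Its curvature is at most
\[
\tfrac1{16}\xi^2+C(\xi|\nabla^2\xi|+|\nabla\xi|^2)\le\tfrac1{16}+\tfrac CL\le\tfrac1{13}.
\]
By \eqref{Rm}, its complete Ricci flow $\hat g(t)$ exists on $[0,1]$ and has $|\Rm|\le(13-8t)^{-1}\le\frac14$. On $B'=B_0(x,L/3)$ we have $\hat g(0)=g(0)$. Theorems \ref{nash}(b) and \ref{eps} therefore give
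\begin{equation}\label{hat}
|\Rm_{\hat g}|(x,1)\le16\sqrt\delta+Ce^{-L^2/C}.
\end{equation}

We compare $g$ with $\hat g$ by Kotschwar's energy method \cite{K}. On $B'\times[0,1]$ the two metrics are uniformly equivalent, and the derivatives of both curvatures are bounded. Put $v=g-\hat g$, $\Gamma=\nabla-\hat\nabla$ and $Z=\Rm_g-\Rm_{\hat g}$. These tensors are bounded, and they vanish at $t=0$. By \cite{K},
\begin{gather*}
|\partial_tv|\le C|Z|,\qquad|\partial_t\Gamma|\le C(|v|+|\Gamma|+|\nabla Z|),\\
|\partial_tZ-\Delta Z-\operatorname{div}\mathcal U|\le C(|v|+|\Gamma|+|Z|),
\end{gather*}
for a tensor $\mathcal U$ with $|\mathcal U|\le C(|v|+|\Gamma|)$.

For $b>0$ let $\omega=e^{-bd}\min\{1,(L/3-d)_+\}$, and put $E(t)=\int(|v|^2+|\Gamma|^2+|Z|^2)\omega^2$. We integrate by parts and absorb all terms containing $\nabla Z$ into $-2\int|\nabla Z|^2\omega^2$. Since $\Vol B'\le e^{CL}$, this gives
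\[
E'\le CE+C\int(|v|^2+|\Gamma|^2+|Z|^2)|\nabla\omega|^2\le C_2(1+b^2)E+e^{C_2L-bL/2}
\]
with $C_2=C_2(n)$. For $b=L/(4C_2)$ we obtain $\int_{B_0(x,1)}(|v|^2+|Z|^2)\le e^{2b}E(1)\le Ce^{-L^2/C}$ at time $1$. The ball $B_0(x,1)$ has bounded geometry, and $\nabla v$ and $\nabla Z$ are bounded. Hence $|v|+|Z|\le Ce^{-L^2/C}$ at $(x,1)$. Together with \eqref{hat}, this proves the lemma.
\end{proof}

\section{The proofs of the pseudolocality theorems}\label{proofs}

The overall scheme is that of Perelman \cite{P} and Wang \cite{W2}. A curvature bound near the base point allows Corollary \ref{balls} to carry the entropy bound forward on a large ball. A blow-up argument then improves the curvature bound, and a continuity argument closes the loop. Lemma \ref{local} turns the resulting rough bound into the sharp one. We begin with the threshold.

\begin{proof}[Proof of Theorem \ref{gap}]
Scale a complete nonflat ancient flow so that $\sup|\Rm|=\frac14$. Theorems \ref{eps} and \ref{nash}(a) give $|\Rm|\le16\sqrt{-\Ent}$ everywhere. Hence $-\Ent\ge2^{-12}$.

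On a complete shrinking soliton, $\inf_\tau\bmu(M,g,\tau)$ equals the soliton entropy, which is the logarithm of the Gaussian density \cite[Theorem 1.1]{LW}. So the shrinking sphere gives $\delta_n\le-\log\Theta_n$.

Let $n\le3$, and consider a flow as in the definition of $\delta_n$ with $\Ent>-\infty$. It has nonnegative curvature operator \cite{Chen} and is noncollapsed at all scales. By \cite[Proposition 11.2]{P}, a sequence of its blow-downs converges smoothly to a nonflat shrinking soliton. Lower bounds for $\bmu$ pass to smooth limits, so $\Ent$ is at most the entropy of this soliton. The soliton is a quotient of $S^2$ if $n=2$, and of $S^3$ or $S^2\times\mathbb R$ if $n=3$ \cite{CCZ}. Quotients have smaller density, and $S^2\times\mathbb R$ has density $\Theta_2=2/e<2\sqrt\pi e^{-3/2}=\Theta_3$. Hence $\Ent\le\log\Theta_n$.
\end{proof}

\begin{lem}\label{blow}
For $0\le\delta<\delta_n$ there are $a$ and $L_1$, depending only on $n$ and $\delta$, with the following property. Let $g(t)$, $t\in[\frac12,1]$, be a Ricci flow and let $L\ge L_1$. Suppose that $B_t(x_0,L)\Subset M$ for all $t$, and that $\bnu(B_t(x_0,L),g(t),1-t)\ge-\delta$ for all $t<1$. Then $|\Rm|(\cdot,1)<a$ on $B_1(x_0,L/4)$. If $\delta=2\cdot10^{-6}$, we may take $a=1/16$.
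\end{lem}

\begin{proof}
Suppose not. Then there are flows with $L_i\to\infty$ and points $y_i\in B_1(x_0,L_i/4)$ with $|\Rm|(y_i,1)\ge a_i$. Here $a_i\to\infty$ for the first assertion, and $a_i=1/16$ for the second. We mostly omit the index $i$.

Put $A=L/4$. On the compact subset $\{d_t(x_0,\cdot)\le L/2\}$ of space-time, let
\[
\omega=\min\Big\{\sqrt{t-1/2},\ \frac{L/2-d_t(x_0,\cdot)}A\Big\}.
\]
Let $(\bar x,\bar t)$ maximize $\omega^2|\Rm|$. Denote the values of $|\Rm|$, $\omega$ and $d_t(x_0,\cdot)$ at this point by $\Lambda$, $\bar\omega$ and $\bar d$. Then $\bar\omega^2\Lambda\ge a_i/2$. On the set
\[
\mathcal P=\big\{\bar t-\tfrac34\bar\omega^2\le t\le\bar t,\ \ d_t(x_0,\cdot)\le\bar d+\tfrac12A\bar\omega\big\}
\]
we have $\omega\ge\bar\omega/2$, and so $|\Rm|\le4\Lambda$.

Let $b=\min\{3a_i/8,A\}$, so that $b/\Lambda\le\frac34\bar\omega^2$. We follow a point of $B_{\bar t}(\bar x,A\bar\omega/4)$ backward for time $b/\Lambda$. By Lemma \ref{dist}(b), while it stays in $\mathcal P$ its distance from $x_0$ grows by at most $2\gamma b\Lambda^{-1/2}\le2\gamma\sqrt A\,\bar\omega$. This is less than $A\bar\omega/4$ for large $i$. Hence $B_{\bar t}(\bar x,A\bar\omega/4)\times[\bar t-b/\Lambda,\bar t\,]\subset\mathcal P$.

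Rescale by $\Lambda$ and move $\bar t$ to $0$. We obtain flows on $[-b,0]$, on balls whose radii tend to infinity, with $|\Rm|\le4$ and $|\Rm|(\bar x,0)=1$. At each time $t<0$ these sets have $\bnu(\cdot,g(t),-t)\ge-\delta$. Theorem \ref{facts}(a), applied at time $-1/100$, gives noncollapsing at $\bar x$. So a subsequence converges to a complete flow on $(-b_\infty,0]$ with
\[
|\Rm|\le4,\qquad|\Rm|(x_\infty,0)=1,\qquad\bmu(M_\infty,g(t),-t)\ge-\delta.
\]
By Theorem \ref{nash}(a), $\N_{x_\infty,0}(\tau)\ge-\delta$ for all $\tau<b_\infty$.

In the first case $b_\infty=\infty$. Theorem \ref{nash}(c) then gives $\Ent\ge-\delta>-\delta_n$, contradicting the definition of $\delta_n$. In the second case $b_\infty=3/128>0.023$. Theorem \ref{eps}, applied to the rescaling of the interval $[-0.023,0]$, gives $0.023\le16\sqrt{2\cdot10^{-6}}<0.0227$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
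(i) Put $\delta'=2\cdot10^{-6}$ if $\delta\le10^{-6}$, and $\delta'=(\delta+\delta_n)/2$ otherwise. Let $a$ and $L_1$ be given by Lemma \ref{blow} for $\delta'$. Choose $L_0\ge\max\{8L_1,100\}$ so large that $\delta+e^{-L_0^2/1280}\le\delta'$ and that $L_0/2$ exceeds the constant $C(n,a)$ of Corollary \ref{balls}.

Call $t_1\in(0,T]$ \emph{good} if $|\Rm|\le a/t$ on $B_t(x_0,\sqrt t)$ for all $t\in(0,t_1]$. Small times are good because the flow is smooth, and the set of good times is closed in $(0,T]$.

Let $t_1$ be good, and let $t\in[t_1/2,t_1)$ and $0<\tau\le t_1-t$. Apply Corollary \ref{balls} on $[0,t]$ with $r=L\sqrt{t_1}/2$. Since $r\le L\sqrt{t+\tau}$, hypothesis \eqref{ent} gives
\begin{equation}\label{later}
\bnu\big(B_t(x_0,L\sqrt{t_1}/8),g(t),t_1-t\big)\ge-\delta-e^{-L^2/1280}\ge-\delta'.
\end{equation}
After scaling, Lemma \ref{blow} yields
\begin{equation}\label{rough}
|\Rm|(\cdot,t_1)<a/t_1\qquad\text{on }B_{t_1}(x_0,L\sqrt{t_1}/32).
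\end{equation}
This ball contains the compact closure of $B_{t_1}(x_0,2\sqrt{t_1})$. So if $t_1<T$, slightly later times are also good. Hence all times are good, and \eqref{later} and \eqref{rough} hold for every $t_1\in(0,T]$. This proves (i).

\smallskip
(ii) Now $a=1/16$. Fix $t_1$ and $x\in B_{t_1}(x_0,L\sqrt{t_1}/100)$, and scale so that $t_1=2$. By \eqref{rough},
\[
|\Rm|\le\frac1{16t}\qquad\text{on }\mathcal Q=\big\{\tfrac12\le t\le2,\ \ d_t(x_0,\cdot)<\sqrt2L/64\big\}.
\]
If $L_0(n)$ is large, Lemma \ref{dist}(b) gives $d_t(x_0,x)\le\sqrt2L/100+C\le\sqrt2L/80$ for $t\in[\frac12,2]$. While a curve stays in $\mathcal Q$, its length changes by a factor of at most $C$. A continuity argument starting from $t=1$ now shows that $B_1(x,cL)\times[\frac12,2]\subset\mathcal Q$ for a small $c=c(n)$. By \eqref{later},
\begin{equation}\label{slice}
\bnu\big(B_1(x,cL),g(1),1\big)\ge-\delta-e^{-L^2/1280}.
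\end{equation}
Lemma \ref{local}, with time shifted by $1$, gives $|\Rm|(x,2)\le16\sqrt\delta+Ce^{-L^2/C}$. Multiplying by $t_1=2$ gives \eqref{sharp}.

\smallskip
(iii) Take any sequence of flows and points with $\delta_i\to0$ and $L_i\to\infty$, normalized as in (ii). By the curvature bound on $\mathcal Q$, \eqref{slice} and Theorem \ref{facts}(a), a subsequence based at $x_i$ converges smoothly on $[1,2]$ to a complete flow of bounded curvature. The limit has $\bnu(M_\infty,g(1),1)\ge0$. By Theorem \ref{facts}(c), $g(1)$ is Euclidean, and by \eqref{Rm} the limit stays flat. Smooth convergence to Euclidean space at time $2$ gives both bounds for large $i$. This proves (iii).
\end{proof}

The existence theorem now follows from the inductive construction of Hochard \cite{Ho} and Simon and Topping \cite{ST2}, which is also used in \cite{Cheng}. Theorem \ref{main} applies directly to the glued flow, so no entropy has to be tracked across the steps.

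\begin{proof}[Proof of Theorem \ref{exist}]
Let $a$ and $L_0$ be as in Theorem \ref{main}, and put $T'=\min\{T,\epsilon r^2\}$. Here the constants $C$ may also depend on $a$ and $L_0$. We construct flows on $U_{s_k}\times[0,t_k]$ with $g(0)=g_0$ and $|\Rm|\le a/t$. Since $g_0$ has bounded curvature on $U$, Theorem \ref{hochard} gives the first one, with $s_1=r$ and some small $t_1\in(0,T')$.

Suppose the $k$-th flow is given and $t_k<T'$. Put $\rho=\sqrt{t_k/a}$ and $t_{k+1}=\min\{(1+\beta/a)t_k,T'\}$. By Lemma \ref{dist}(c), $B_{t_k}(x,\rho)\Subset U_{s_k}$ for every $x\in V:=U_{s_k+C\sqrt{t_k}}$. Theorem \ref{hochard}, applied to $g(t_k)$, extends the flow to $V\times[0,t_{k+1}]$ with $|\Rm|\le C/t$. The extension is smooth across $t_k$, since the equation determines all time derivatives there.

Let $s_{k+1}=s_k+C'\sqrt{t_k}$ with $C'$ large, and let $x\in U_{s_{k+1}}$. Lemma \ref{dist}(c) gives $B_t(x,L_0\sqrt{t_{k+1}})\Subset V$ for all $t\le t_{k+1}$. If $\epsilon\le L_0^{-2}$, then \eqref{ent} holds at $x$ with $L=L_0$ and $T=t_{k+1}$. So Theorem \ref{main}(i) restores the bound $|\Rm|\le a/t$ on $U_{s_{k+1}}\times(0,t_{k+1}]$.

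The times $t_k$ grow geometrically and reach $T'$ after finitely many steps. For $\epsilon$ small, $s_k\le r+C\sqrt{T'}\le3r/2$ throughout. We thus have a flow on $U_{3r/2}\times[0,T']$ with $|\Rm|\le a/t$. For $x\in U_{2r}$ and $t\le T'$, Lemma \ref{dist}(c) gives $B_t(x,r/4)\Subset U_{3r/2}$. It remains to apply Theorem \ref{main} at $x$ on $[0,t]$, with $L=r/(4\sqrt t)$. This is at least $L_0$ when $\epsilon$ is small.
\end{proof}

\section{The applications and the optimality of the estimates}\label{applications}

\begin{proof}[Proof of Corollary \ref{perelman}]
Fix $t$. By Theorem \ref{facts}(b), $\bnu(B_0(x_0,r),g(0),t)\ge-2\delta-t/r^2$, which is at least $-10^{-6}$ if $\epsilon$ is small. Apply Theorem \ref{main}(ii) on $[0,t]$ with $L=r/\sqrt t$. This gives
\[
t|\Rm|\le32\sqrt{2\delta+t/r^2}+Ce^{-r^2/(Ct)}\le46\sqrt\delta+C\sqrt t/r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
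Apply Theorem \ref{exist} to $U=B_{g_0}(x_0,i)$ for $i\to\infty$. The bound $|\Rm|\le a/t$ and Chen's local estimate \cite[Corollary 3.2]{Chen} bound the curvature on each compact set up to $t=0$, uniformly in $i$. By the derivative estimates, a subsequence converges smoothly to a flow on $M\times[0,\min\{T,\epsilon r^2\}]$ with $|\Rm|\le a/t$. Lemma \ref{dist}(c) shows that the limit is complete. Theorem \ref{main} then gives the remaining estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
In both cases the metric generates a complete ancient flow, which is static or self-similar. We claim that this flow has $\bmu\ge-\delta$ at all times and scales, for some $\delta<2^{-12}$. For a Ricci-flat manifold with asymptotic volume ratio $\theta$, Brendle's isoperimetric inequality \cite{Br} and Theorem \ref{facts}(b) give $\bmu\ge\log\theta$. For a soliton the claim is \cite[Theorem 1.1]{LW}.

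Theorem \ref{main}(i) needs no curvature bound. Applied on time intervals of length $T$, it gives $|\Rm|\le a/T$ for every $T$. So the metric is flat. A complete flat manifold with positive asymptotic volume ratio is Euclidean, and a flat shrinking soliton is Gaussian.
\end{proof}

We close with the examples announced in the introduction.

\begin{thm}
Fix $n\ge2$.
\begin{enumerate}[\rm(a)]
\item Theorem \ref{main}{\rm(i)} is false for every $\delta>\delta_n$.
\item In \eqref{sharp}, the term $32\sqrt\delta$ cannot be replaced by any function that is $o(\sqrt\delta)$ as $\delta\to0$.
\item In \eqref{sharp}, the last term cannot be replaced by $e^{-\lambda(L)}$ with $\lambda(L)/L^2\to\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Take a complete ancient flow with $\Ent\ge-\delta$ and, after a time translation, $\Rm(x_0,0)\ne0$. On $[-T,0]$ it satisfies \eqref{cpt} and \eqref{ent} for every $L$. But $T|\Rm|(x_0,0)\to\infty$ as $T\to\infty$.

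\smallskip
(b) We claim that on the unit sphere, $\bmu(B(x_0,\theta_0),g,\tau)\ge-C\tau^2$ for some $\theta_0>0$ and all small $\tau$. Granting this, the shrinking sphere on $[0,T]$ satisfies the hypotheses with $\delta=CT^2$ and $L=\theta_0/\sqrt T$. Then $T|\Rm|\ge cT$ at time $T$, while $e^{-L^2/C}=o(T)$. This proves (b).

To prove the claim, let $\theta=d(x_0,\cdot)$ and put
\[
f=\frac{\theta^2}{4\tau}+p,\qquad p=b-c_0\theta^2-n\theta^4,\qquad c_0=\frac{n-1}3+C_3\tau.
\]
Choose $b$ so that $u=(4\pi\tau)^{-n/2}e^{-f}$ has mass one on $B(x_0,\theta_0)$. The volume density in normal coordinates is $1-\frac{n-1}6\theta^2+O(\theta^4)$. Therefore
\[
b=2n\tau\Big(c_0-\frac{n-1}6\Big)+O(\tau^2)=\frac{n(n-1)}3\tau+O(\tau^2).
\]
A direct computation gives
\[
Q=(n-1)(\theta\cot\theta-1)+n(n-1)\tau+2\tau\Delta p-\tau p'^2-\theta p'+p.
\]
For $\theta\le1$ and $\tau$ small we have
\begin{gather*}
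\theta\cot\theta-1\ge-\tfrac13\theta^2-\theta^4,\qquad p-\theta p'=b+c_0\theta^2+3n\theta^4,\\
2\Delta p-p'^2\ge-4nc_0-C\theta^2.
\end{gather*}
Fixing $C_3$ large, we get $Q\ge b+n(n-1)\tau-4nc_0\tau\ge-C\tau^2$.

The distribution of $\theta$ under $u\,dg$ has density proportional to $e^{-f}\sin^{n-1}\theta$. If $\theta_0$ is small, its potential satisfies $f''+(n-1)/\sin^2\theta\ge1/(2\tau)$ on $(0,\theta_0)$. By the Bakry--\'Emery criterion \cite{BE},
\[
\int\eta^2\log\eta^2\,u\le4\tau\int|\nabla\eta|^2u
\]
for radial $\eta$ with $\int\eta^2u=1$. Now \eqref{cut} gives $\mathcal W\ge-C\tau^2$ for radial test functions. Spherical symmetrization extends this to all test functions, which proves the claim.

\smallskip
(c) Let $(M,g(0))$ be the boundary of a smooth convex body in $\mathbb R^{n+1}$ with a flat face, and let $B_0(x_0,r)$ lie in this face. For small $T$ the hypotheses hold with $\delta=0$ and $L=r/\sqrt T$. We have $\Box R\ge0$, and initially $R\ge0$ and $R\not\equiv0$. The Gaussian lower bound for the heat kernel \cite[Chapter 26]{RF3} gives
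\[
TR(x_0,T)\ge T\int R\,d\m_{x_0,T;0}\ge e^{-C'L^2}
\]
for small $T$, where $C'$ does not depend on $T$.
\end{proof}

\end{document}
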